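\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\av}{\operatorname{av}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wz}{\langle z\rangle}

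\title[The K\"ahler--Yang--Mills equations and Galois conjugation]
{Solvability of the K\"ahler--Yang--Mills equations is not an algebraic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The K\"ahler--Yang--Mills equations couple a K\"ahler metric on a polarized manifold to a hermitian metric on a vector bundle. They were introduced as a tool for the moduli problem of varieties with bundles, and their solvability has been expected to be governed by an algebro-geometric stability condition. We prove that no such condition exists in large dimension. We construct a polarized manifold over $\QQ$, a rational coupling constant, and two polystable bundles conjugate under an automorphism of $\CC$, such that the equations have a solution for one bundle and none for the other. In an algebraic family of bundles, the solvable locus can be open and non-empty while its complement lies in no countable union of proper subvarieties. The examples come from gravitating vortices with many Higgs fields on $\PP^m\times\PP^m$.
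\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a projective manifold with an ample line bundle $\mathcal L$, and $E$ a holomorphic vector bundle of degree zero over $M$. For a coupling constant $\alpha>0$, the K\"ahler--Yang--Mills equations are
\begin{equation}\label{eq:KYM}
\begin{split}
\Lambda_\omega\Theta_H&=0,\\
S_\omega-\alpha|\Theta_H|^2&=c.
\end{split}
\end{equation}
The unknowns are a K\"ahler form $\omega\in2\pi c_1(\mathcal L)$ and a hermitian metric $H$ on $E$, both smooth. Here $\Theta_H=iF_H$ is the Chern curvature, $S_\omega$ is the scalar curvature, and the constant $c$ is fixed by the topology. Up to a universal factor in $\alpha$, this is the system introduced by \'Alvarez-C\'onsul, Garcia-Fernandez and Garc\'ia-Prada \cite{AGG1,GF}. Their aim, following a suggestion of Yau, was to study moduli of varieties equipped with bundles by means of canonical metrics.

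This programme needs the existence of solutions to be an algebraic property of $(M,\mathcal L,E)$. That is the case for the two equations which \eqref{eq:KYM} combines, by the Donaldson--Uhlenbeck--Yau theorem and by the recent Yau--Tian--Donaldson correspondences \cite{BJ,CC,DZ}. The best evidence for the coupled system comes from its dimensional reduction to a Riemann surface, the gravitating vortex equations \cite{AGG2}. On $\PP^1$, with non-negative topological constant and admissible volume, these are solvable exactly when the divisor of the Higgs field is GIT polystable. This correspondence was put forward in \cite{AGGP}, building on work of Y. Yang, and completed in \cite{AGGPY,FPY}.

In higher dimension, the known solutions are mostly perturbative or highly symmetric \cite{AGG1,GP,KT}. A notion of $\alpha$-K-stability was proposed in \cite{GF}, and Futaki and Shi \cite{FS} computed slopes of the $\alpha$-K-energy with a view to such a condition. Pingali and Yao \cite{PY} proved uniqueness for simple bundles on manifolds with discrete automorphism group, and point to a joint stability condition that remains to be formulated.

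We show that the search for an algebraic criterion cannot succeed in general.

\begin{theorem}\label{th:main}
For every sufficiently large $m$ there exist
\begin{itemize}
\item a manifold $M=\PP^m\times\PP^m\times\PP^1\times\dots\times\PP^1$, an ample line bundle $\mathcal L$ on it, and a rational number $\alpha>0$;
\item an algebraic family $(E_s)_{s\in T}$ of vector bundles of degree zero on $M$, defined over $\QQ$ and parametrized by a Zariski open subset $T$ of an affine space,
\end{itemize}
such that the set $T_{\rm sol}$ of those $s$ for which \eqref{eq:KYM} has a solution on $(M,\mathcal L,E_s)$ has the following properties.
\begin{enumerate}
\item $T_{\rm sol}$ is non-empty and open in the Euclidean topology.
\item $T\setminus T_{\rm sol}$ contains a real submanifold $\Gamma$ that lies in no countable union of proper algebraic subvarieties of $T$. The bundles $E_s$ with $s\in\Gamma$ are polystable.
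\end{enumerate}
\end{theorem}

In particular $T_{\rm sol}$ is not constructible, and it does not contain the very general point of $T$. So the triples that admit solutions do not form an algebraic subfamily of the family of all triples.

A field automorphism $\varsigma$ of $\CC$ acts on triples by conjugating the coefficients of their defining equations. It leaves the underlying schemes and sheaves unchanged.

\begin{theorem}\label{th:galois}
For $M,\mathcal L,\alpha$ as above, there are a polystable bundle $E$ and $\varsigma\in\Aut(\CC)$ such that \eqref{eq:KYM} has a solution on $(M,\mathcal L,E)$ and has none on the conjugate triple $(M,\mathcal L,E^\varsigma)$. The bundle $E^\varsigma$ is also polystable.
\end{theorem}

Subsheaves, algebraic test configurations, weights of $\CC^*$-actions and intersection numbers are all preserved by conjugation. We obtain:

\begin{corollary}\label{cor:none}
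No property of $(M,\mathcal L,E,\alpha)$ that is invariant under $\Aut(\CC)$ is equivalent to the solvability of \eqref{eq:KYM}. This excludes $\alpha$-K-polystability, its uniform versions, and every other condition formulated in terms of the algebraic data just listed.
\end{corollary}

These results leave room for stability to be necessary for existence, or equivalent to the existence of singular solutions. We make no claim about the analytic notion of geodesic stability of \cite{AGG1}, or about small dimensions. The threshold for $m$ is not computed.

The set $\Gamma$ consists of parameters for which \eqref{eq:KYM} has a \emph{singular} solution, and convexity of the energy then rules out smooth ones (Section~\ref{sec:non}). The singularity is modelled on a K\"ahler cone on $\CC^{2m}$, which arises from a resonance in an ordinary differential equation as $m\to\infty$ (Section~\ref{sec:cone}). Placing this cone in a compact solution imposes finitely many \emph{real} conditions on the bundle. In Sections~\ref{sec:twisted} and~\ref{sec:vortices} we meet these conditions by moving the Higgs fields of a gravitating vortex, with the polarization and the coupling constant held fixed. We then show that the conditions cut out a submanifold whose tangent spaces lie in no complex hyperplane. This is the source of the non-algebraicity.

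Several of our tools are borrowed. The bundles come from the dimensional reduction of \cite{AG,AGG2}, and the passage from vortices to holomorphic maps is the adiabatic limit familiar from \cite{GS}. The cone uses the momentum construction (cf.~\cite{HS}), and its selection by a resonance recalls that of the profiles in \cite{MRRS}. The twisting argument of Section~\ref{sec:non} is modelled on \cite{BB,BDL}.

\section{The K\"ahler--Yang--Mills equations and quiver vortices}\label{sec:prelim}

In this section we establish an energy inequality and define the family $E_s$. We write $dd^c=i\partial\bar\partial$, $\Delta=\Lambda dd^c$ and $S=\Lambda\operatorname{Ric}$, with $\Lambda\omega=|\omega|^2$ equal to the complex dimension. The average of a function for the volume form of $\omega$ is denoted by $\av$.

\subsection{The $\alpha$-K-energy}

On pairs $(\varphi,H)$ formed by a K\"ahler potential and a hermitian metric there is a functional $\cD$ with
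\[
d\cD=\int\dot\varphi\,\big(|\Theta|^2-|\Lambda\Theta|^2\big)\vol+2\int\tr(H^{-1}\dot H\,\Lambda\Theta)\vol .
\]
It is the Bott--Chern functional of $-\tr\Theta^2$. That is, along a family of pairs over an annulus $\mathbb A$, the form $dd^c\cD$ is the fibre integral of $-\tr(\Theta\wedge\Theta)\wedge\Omega^{D-1}/(D-1)!$. Here $D=\dim M$, and $\Theta,\Omega$ are the induced forms on $M\times\mathbb A$ (see \cite{AGG1,FS,PY}).

The $\alpha$-K-energy $\cM$ is the Mabuchi functional plus $\alpha\cD$, corrected by a multiple of the Monge--Amp\`ere energy so that it is invariant under $\varphi\mapsto\varphi+1$. For a smooth closed form $\chi\geq0$, define $\cJ_\chi$ by $d\cJ_\chi=\int\dot\varphi(\Lambda\chi-\av\Lambda\chi)\vol$. The following is a quantitative form of the lower bound of Pingali and Yao \cite{PY}.

\begin{proposition}\label{prop:slope}
Suppose that $(\varphi_0,H_0)$ satisfies $\Lambda\Theta=0$, and let $f=S-\alpha|\Theta|^2-\Lambda\chi$ at this pair. Then, for every $(\varphi_1,H_1)$,
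\[
(\cM+\cJ_\chi)(\varphi_1,H_1)\geq(\cM+\cJ_\chi)(\varphi_0,H_0)-\|f-\av f\|_{L^1}\sup|\varphi_1-\varphi_0|.
\]
\end{proposition}

\begin{proof}
Let $\varphi_t$ be Chen's weak geodesic \cite{Chen}, so that $|\dot\varphi_0|\leq\sup|\varphi_1-\varphi_0|$. Along it the Monge--Amp\`ere energy is affine and $\cJ_\chi$ is convex. By \cite[Theorem 3.4 and Lemma 3.5]{BB}, the increment of the Mabuchi functional is at least its differential at $\varphi_0$ applied to $\dot\varphi_0$. It therefore suffices to prove
\[
\cD(\varphi_1,H_1)-\cD(\varphi_0,H_0)\geq\int\dot\varphi_0|\Theta_{H_0}|^2\vol.
\]
The geodesic is a $C^1$ limit of smooth $S^1$-invariant potentials, with the same boundary values, whose forms $\Omega$ are K\"ahler on $M\times\overline{\mathbb A}$ \cite{Chen}. For each such $\Omega$, Donaldson's solution of the Dirichlet problem \cite{Don} gives a unique, hence $S^1$-invariant, hermitian metric with $\Lambda_\Omega\Theta=0$ and boundary values $H_0,H_1$. Then $-\tr\Theta^2\wedge\Omega^{D-1}\geq0$, so $\cD$ is convex along the resulting path. The term containing $\dot H$ in its initial derivative vanishes by hypothesis. The inequality follows in the limit.
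\end{proof}

\subsection{A family of bundles}\label{sub:family}

Let $X=\PP^m\times\PP^m$, $n=2m$, $\cO(k)=\cO(k,k)$ and $L=\cO(1,-1)$. K\"ahler forms on $X$ will lie in $2\pi c_1(\cO(1))$, so that $L$ has degree zero. Let $\iota$ be the involution acting trivially on the first factor and by $\operatorname{diag}(1,-1,\dots,-1)$ on the second.

For $\ell$ even, let $V\subset H^0(X,\cO(\ell))$ be the space of $\iota$-invariant polynomials. It has a basis of monomials and defines a finite morphism $X\to\PP(V^*)$. Put $N=\dim V+1$. Let $T\subset V^N$ be the set of $s=(s_1,\dots,s_N)$ such that any $N-1$ of the $s_j$ are linearly independent.

Fix positive integers $d,K$ and a rational number $\lambda>n\ell$. Let $I=\{1,\dots,N\}\times\{1,\dots,K\}$, and write $s_i=s_j$ for $i=(j,k)\in I$. Set
\[
\bar\Phi=\frac{\lambda-n\ell}{NK},\qquad M=X\times\PP^1_*\times\prod_{i\in I}\PP^1_i .
\]
Give $\PP^1_*$ the round metric $\omega_*$ with $S=\lambda$, and $\PP^1_i$ the round metric $\omega_i$ with $S=\lambda+\bar\Phi$. The resulting K\"ahler class on $M$ is $2\pi$ times a rational class. It becomes $2\pi c_1(\mathcal L)$ after multiplying both $\omega$ and $\alpha$ by an integer, which preserves \eqref{eq:KYM}; we suppress this rescaling.

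Since $H^1(\PP^1,\cO(-2))=\CC$, the sections $s_i$ define an extension
\[
0\to\cO(\ell)\to F_s\to\bigoplus_{i\in I}\cO_{\PP^1_i}(2)\to0 .
\]
We put
\[
E_s=L^d\oplus\big(F_s\otimes\cO_{\PP^1_*}(-2)\big).
\]
Both summands have degree zero, and the family is defined over $\QQ$.

The group $G=SU(2)^{NK+1}$ acts on $(M,E_s)$. As a smooth $G$-bundle, $E_s$ is a sum of line bundles with distinct isotropy characters. A $G$-invariant pair thus consists of a K\"ahler form $\omega$ on $X$ and hermitian metrics on $L$, on $\cO(\ell)$, and on a trivial line bundle over $X$ for each $i$. Call their curvatures $B$, $\Theta_0$ and $\Theta_i$. Represent the $i$-th extension class by $s_i$ times a parallel unit $(0,1)$-form on $\PP^1_i$. Let $\Phi_i$ be its squared norm, and $\Phi=\sum_i\Phi_i$.

\begin{lemma}
For $G$-invariant pairs, \eqref{eq:KYM} is equivalent to the gravitating quiver vortex equations on $X$:
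\begin{gather}
\Lambda B=0,\qquad\Lambda\Theta_0=\lambda-\Phi,\qquad\Lambda\Theta_i=\Phi_i-\bar\Phi,\label{eq:vortex}\\
S=c+\alpha\Big[d^2|B|^2+2\lambda\Lambda\Theta_0+2\Delta\Phi+|\Theta_0|^2-(\Lambda\Theta_0)^2+\sum_i\big(|\Theta_i|^2-\Phi_i^2\big)\Big].\label{eq:scalar}
\end{gather}
\end{lemma}

\begin{proof}
The diagonal entries of the curvature of $F_s$ are $\Theta_0+\sum\Phi_i\omega_i$ and $\Theta_i+(\lambda+\bar\Phi-\Phi_i)\omega_i$. The other entries are trace-free. Those in positions $(0,i)$ and $(i,0)$ have squared norm $|\nabla s_i|^2$, and that in position $(i,i')$ has squared norm $\Phi_i\Phi_{i'}$. This gives \eqref{eq:vortex}, and
\[
|\Theta_{F_s}|^2=|\Theta_0|^2+\Phi^2+\sum_i\big(|\Theta_i|^2+(\lambda+\bar\Phi-\Phi_i)^2+2|\nabla s_i|^2\big).
\]
Substitute the Bochner formula $|\nabla s_i|^2=\Delta\Phi_i+(\Lambda\Theta_0-\Lambda\Theta_i)\Phi_i$ and use \eqref{eq:vortex}. Up to a constant, the result is $|\Theta_0|^2+2\Delta\Phi-\Phi^2+\sum(|\Theta_i|^2-\Phi_i^2)$. Finally $\Phi^2=(\lambda-\Lambda\Theta_0)^2$.
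\end{proof}

\subsection{Symmetries and deformations}

We use two facts about a solution of \eqref{eq:KYM}.
\begin{enumerate}
\item[(a)] If $H^1(M,\RR)=0$, the Lie algebra of $\Aut(M,E)$ is the complexification of that of the subgroup preserving the solution \cite[Theorem 3.6 and its proof]{AGG3}.
\item[(b)] The linearization of the moment map equations at the solution is elliptic and self-adjoint, and the elements of its kernel define infinitesimal automorphisms of $(M,E)$ \cite[Section 4]{AGG1}.
\end{enumerate}

\begin{lemma}\label{lem:open}
If $s\in T_{\rm sol}$, there is a $G$-invariant solution. It deforms to a solution for all nearby $s$. For any K\"ahler form $\chi$ on $X$, it also deforms, for small $t$, to a solution of $\Lambda\Theta=0$, $S-\alpha|\Theta|^2-t\Lambda\chi=\mathrm{const}$.
\end{lemma}

\begin{proof}
By (a), the symmetries of the solution contain a maximal connected compact subgroup of the linear algebraic group $\Aut(M,E_s)$. So a pull-back of the solution is $G$-invariant.

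A $G$-invariant infinitesimal automorphism covers a vector field on $X$ tangent to the divisor of each $s_j$. Lifted to $\cO(\ell)$, this field has every $s_j$ as an eigenvector. It therefore preserves $V$ and acts on it by a scalar, since $s\in T$. Hence it is tangent to the fibres of the finite map $X\to\PP(V^*)$, and so vanishes.

By (b), the invariant kernel and cokernel thus consist of constant potentials and of scalars on the two summands of $E_s$. The corresponding integrals of the equations vanish for topological reasons. The implicit function theorem applies.
\end{proof}

\section{A conical solution}\label{sec:cone}

The aim of this section is to construct the local model of the singularity. Write $\CC^n=\CC^m\times\CC^m$, and let $\iota$ exchange the factors. Notation introduced after Theorem~\ref{th:cone} is local to this section.

\subsection{Statement and reduction to an ordinary differential equation}

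\begin{theorem}\label{th:cone}
For all large $m$ there exist $a>1$ and smooth functions $R>0$ and $v_c\not\equiv0$ on $\CC^n\setminus0$, invariant under $U(m)\times U(m)$ and $\iota$, with the following properties.
\begin{enumerate}
\item $R$ and $v_c$ are homogeneous of degrees $2/a$ and $1/a$, and $dd^cR$ is K\"ahler.
\item For this cone metric, $\Delta v_c=0$ and $S=|dd^cv_c|^2\not\equiv0$.
\item Let $r=R^{1/2}$. An $\iota$-invariant harmonic function that is homogeneous in $r$ of degree in $[0,1]$ is a constant or a multiple of $v_c$.
\end{enumerate}
\end{theorem}

Let $\Psi$ be a smooth even function on $[-1,1]$, positive in the interior, with $\Psi(\pm1)=0$ and $\Psi'(\pm1)=\mp2a$. For $(z',z'')\in\CC^n$ put $t=\log(|z'|^2/|z''|^2)$. Define $x(t)$ and $R$ by
\[
2a\,\frac{dx}{dt}=\Psi(x),\quad x(0)=0,\qquad \log R=\frac1a\log(|z'||z''|)+\frac1{2a}\int_0^tx\,dt .
\]
The boundary conditions make $R$ smooth and strictly plurisubharmonic on $\CC^n\setminus0$. The moment maps of the two central circles are $R(1\pm x)/2a$.

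Put $q=(1-x^2)^{m-1}$. The determinant of the metric is a constant multiple of $R^nq\Psi|z'|^{-2m}|z''|^{-2m}$. On invariant functions,
\[
\Delta=R^{1-n}\partial_RR^n\partial_R+(Rq)^{-1}\partial_xq\Psi\partial_x .
\]
Consequently
\[
RS=\frac{4am(m-1)}{1-x^2}-n(n-1)-\frac{(q\Psi)''}q .
\]
Let $v_c=2R^{1/2}g(x)$ and $\sigma=2\Psi g'$. On the span of the two Euler fields, the endomorphism $R^{1/2}dd^cv_c$ has matrix
$\left(\begin{smallmatrix}g/2&g'\\ \sigma/2&g+\sigma'\end{smallmatrix}\right)$.
Its other eigenvalues are $g\pm\sigma/(1\pm x)$, each of multiplicity $m-1$. So the equations in (2) read
\begin{gather}
(q\sigma)'=-(n-\tfrac12)qg,\label{eq:harm}\\
RS=\frac{g^2}4+\sigma g'+(g+\sigma')^2+(m-1)\Big[\Big(g+\frac\sigma{1+x}\Big)^2+\Big(g-\frac\sigma{1-x}\Big)^2\Big].\label{eq:scal}
\end{gather}

Set $w=x^2$, $\varepsilon=1/m$ and
\[
D=w\partial_w,\qquad J=\varepsilon(1-w)\big(w\partial_w^2+\tfrac32\partial_w\big).
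\]
Write $\Psi=(1-w)(1-\eta(w))$ and $\sigma=\sqrt{2m}\,x(1-w)u(w)$. Then \eqref{eq:harm} says that $g=\sqrt{2m}\,\hat g$, where
\[
\hat g=\frac{2mwu-\zeta}{2m-1/2},\qquad\zeta=(1-w)(u+2Du).
\]
The relation $\sigma=2\Psi g'$ becomes \eqref{eq:u} below with $\mu=0$. With $h$ defined by \eqref{eq:eta}, equation \eqref{eq:scal} becomes
\begin{equation}\label{eq:hint}
(1-\varepsilon)wh-\tfrac\varepsilon2(1-w)(h+2Dh)=f-(1-\varepsilon)(a-1),
\end{equation}
where
\begin{gather*}
f=(1-w)\big[(1-\varepsilon)wu^2+\tfrac\varepsilon2Q\big],\\
Q=\frac{\hat g^2}4+\frac{w(1-w)u^2}{2(1-\eta)}+(\hat g+\zeta-2wu)^2+2(m-1)(\hat g-wu)^2 .
\end{gather*}
Differentiating \eqref{eq:hint}, we arrive at the following system on $[0,1]$:
\begin{align}
(1+\varepsilon)Du-Ju+(1+\tfrac\varepsilon2)u&=\frac{1-\varepsilon/4}{4(1-\eta)}\,u+\mu bu,\label{eq:u}\\
Dh-Jh+(1-\tfrac\varepsilon2)h&=\partial_wf,\label{eq:h}\\
\eta-\varepsilon(1-w)\partial_w\eta&=h.\label{eq:eta}
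\end{align}
Here $\mu$ is an auxiliary real multiplier and $b$ is a function fixed below.

Conversely, a smooth solution with $\mu=0$ and $\eta<1$ satisfies \eqref{eq:hint} for some constant $a$. Evaluation at $w=1$ gives $a=1-\eta(1)$, which is the boundary condition on $\Psi$.

\subsection{Solving with a multiplier}

Introduce a scale $\rho$ and put
\begin{equation}\label{eq:range}
\tfrac1{100}\leq\varepsilon\rho^{-6}\leq\tfrac1{10},\qquad z=w/\rho,\qquad\beta=\varepsilon/\rho,\qquad b=\frac{z^6}{1+z^6}.
\end{equation}
Then $J=\beta(1-w)(z\partial_z^2+\frac32\partial_z)$, and $\beta$ is comparable to $\rho^5$. Since $\varepsilon\partial_w\zeta=2Ju-\varepsilon(u+2Du)$, we have
\begin{equation}\label{eq:fprime}
\partial_wf=(1+D)u^2+2(u+2Du)Ju+\mathcal R .
\end{equation}
The term $\mathcal R$ is a quadratic form in $(u,Du,Ju)$. Its coefficients are smooth functions of $(w,\varepsilon,\eta,\varepsilon(1-w)\partial_w\eta)$ which vanish when $w=\varepsilon=0$.

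In the limit $m\to\infty$, with $\mu=0$, the system becomes $\eta=h=u^2$ and $Du=(\kappa-1)u$, where $\kappa=1/(4(1-u^2))$. A solution $u_*>0$ is defined by
\[
3-4u_*^2=z^6u_*^8 .
\]
It satisfies $u_*^2\leq\frac34$, $\ \log u_*=\mathrm{const}-\frac{27}{512}z^6+\cdots$, and $\partial_z^ju_*=O((1+z)^{-3/4-j})$.

Fix a large integer $k$, and let $\wz=1+z/k^2$. For functions on $[0,1/\rho]$ set
\[
[F]_j=\sup\wz^j|\partial_z^jF|,\qquad|F|_k=\max_{j\leq k}[F]_j .
\]
Below, $C$ is independent of $k$ and $m$, and $o(1)$ refers to $m\to\infty$ with $k$ fixed, uniformly in $\rho$.

\begin{lemma}\label{lem:model}
Let $(D-J+c)F=F_1$ with $\frac34\leq c\leq1$. For $m$ large, $[F]_j\leq2[F_1]_j$ for all $j\leq k$. If moreover
\[
\wz^k|\partial_z^kF_1|\leq A(1+z)^{-3/4}+A',
\]
then
\[
[F]_k\leq CA/k+2A',\qquad[DF]_k+[JF]_k\leq C\sqrt k\,(A+kA').
\]
\end{lemma}

\begin{proof}
The function $\phi=\partial_z^jF$ satisfies
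\[
\mathsf L_j\phi+\big(c+j+\varepsilon j(j+\tfrac12)\big)\phi=\partial_z^jF_1,
\]
where $\mathsf L_j=(1+j\varepsilon)z\partial_z-\beta(1-w)\big(z\partial_z^2+(j+\tfrac32)\partial_z\big)$. The signs of the first-order coefficient at the two degenerate endpoints give the maximum principle without boundary conditions. The whole operator multiplies the barrier $\wz^{-j}$ by $c+j/\wz+o(1)$. This proves the first claim. It also proves the bound on $[F]_k$, because $(1+z)^{-3/4}\leq Ck^{-1}(c+k/\wz)$.

For $j=k$ it follows that $|\wz^k\mathsf L_k\phi|\leq A''=C(A+kA')$. The function $p=\wz^kz\phi'$ vanishes at $0$. In the variable $y=z/\beta$ it satisfies
\[
(1-w)\frac{dp}{dy}=\Big(1+o(1)-\frac{(k+\frac12)(1-w)}y\Big)p-\wz^k\mathsf L_k\phi .
\]
The coefficient of $p$ is at most $-k^{-1/2}$ for $y\leq k-\sqrt k$, and at least $k^{-1/2}$ for $y\geq k+2\sqrt k$. Integrating from $w=0$ and from $w=1$ respectively gives $|p|\leq\sqrt kA''$ on these two intervals. In between, the coefficient is $O(k^{-1/2})$, and Gronwall's inequality gives $|p|\leq C\sqrt kA''$. Finally, $\partial_z^kDF=k\phi+z\phi'$ and $JF=DF+cF-F_1$.
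\end{proof}

\begin{proposition}\label{prop:mult}
For $m$ large and $\rho$ as in \eqref{eq:range}, the system \eqref{eq:u}--\eqref{eq:eta} has a smooth solution $(u,h,\eta,\mu)$, depending continuously on $\rho$, with
\[
|u-u_*|_k+|h-u_*^2|_k+|\eta-u_*^2|_k+|\mu|=o(1).
\]
\end{proposition}

\begin{proof}
We add the equation $\partial_z^6(u-u_*)(0)=0$. We measure the equations in $|\cdot|_k$. The unknowns are measured by $|\mu|$ plus the norms $|\cdot|_k$ of
\[
u,\ Du,\ Ju,\ h,\ Dh,\ Jh,\ \eta,\ \varepsilon(1-w)\partial_w\eta .
\]
The norm $|\cdot|_k$ is an algebra norm up to a constant, and $|w|_k\leq2$. So the system has uniformly bounded second derivative near $(u_*,u_*^2,u_*^2,0)$. Its value at this point is $o(1)$, since $|wu_*|_k=o(1)$. It suffices to bound the inverse of the linearization uniformly.

By \eqref{eq:fprime}, up to operators of norm $o(1)$ the linearized system is
\begin{align*}
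(D-J+\tfrac34)\dot u&=(\kappa_*-\tfrac14)\dot u+4\kappa_*^2u_*\dot\eta+\dot\mu\,bu_*+F_1,\\
(D-J+1)\dot h&=2(1+D)(u_*\dot u)+2(u_*+2Du_*)J\dot u+F_2,\\
\dot\eta-\varepsilon(1-w)\partial_w\dot\eta&=\dot h+F_3,
\end{align*}
where $\kappa_*=1/(4(1-u_*^2))$. In the first two lines, all coefficients on the right are bounded by $C(1+z)^{-3/4}$. The maximum principle in the third line gives $[\dot\eta]_j\leq2[\dot h+F_3]_j$.

For fixed $m$, the three operators on the left are isomorphisms: they are bijective on polynomials, and we have a priori estimates. The inclusion of the spaces of $\dot u$ and $\dot h$ in $C^k$ is compact. After eliminating $\dot\eta$, the system is therefore a compact perturbation of an invertible triangular one, and has index zero.

Suppose there is a sequence of solutions of norm one, with $m\to\infty$, $|F_i|_k\to0$ and $\partial_z^6\dot u(0)\to0$. A subsequence converges in $C^{k-1}_{\rm loc}[0,\infty)$. In the limit $\dot\eta=\dot h=2u_*\dot u$, and
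\[
(D-8\kappa_*^2u_*^2)(\dot u/u_*)=\dot\mu\,b,\qquad8\kappa_*^2u_*^2=6+O(z^6).
\]
Taylor expansion shows that $\dot u=O(z^6)$ and $\dot\mu=0$. The normalization then forces $\dot u=0$.

So the derivatives of order at most $k-1$ of $\dot u,D\dot u,J\dot u,\dot h,\dot\eta$ tend to zero locally uniformly. Because the coefficients decay, every term on the right of the first two lines that contains such a derivative is $o(1)$ in the weighted supremum norm. By Lemma~\ref{lem:model}, $[\dot u]_j$, $[\dot h]_j$ and $[\dot\eta]_j$ are $o(1)$ for $j<k$.

For $j=k$ the same lemma gives, up to terms $o(1)$,
\begin{gather*}
[\dot u]_k\leq Ck^{-1}([\dot u]_k+[\dot\eta]_k),\qquad[D\dot u]_k+[J\dot u]_k\leq C\sqrt k\,([\dot u]_k+[\dot\eta]_k),\\
[\dot\eta]_k\leq2[\dot h]_k\leq Ck^{-1}([\dot u]_k+[D\dot u]_k+[J\dot u]_k).
\end{gather*}
If $k$ is large, all these quantities tend to zero, and so do the remaining parts of the norm. This is a contradiction.

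The contraction principle now gives a locally unique solution, continuous in $\rho$. It is smooth, because $(D-J+c)^{-1}$ maps $C^j$ into $\{F:F,DF,JF\in C^j\}\subset C^{j+1}$ for every $j$.
\end{proof}

\subsection{The resonance}

All decimals in this subsection are exact.

\begin{proposition}\label{prop:res}
The multiplier satisfies
\[
\mu\rho^{-6}=-0.34992+262.8\cdot\tfrac{27}{512}\,\varepsilon\rho^{-6}+o(1).
\]
\end{proposition}

\begin{proof}
We compare Taylor series at $0$. The coefficients in $z$ are uniformly bounded up to order $k$, and error terms refer to finitely many of these coefficients. Put
\[
\psi=\log u,\qquad y=D\psi,\qquad\eta_0=(1-w)u^2,\qquad\kappa=\frac1{4(1-\eta_0)}.
\]

\emph{Step 1: the expansion.} The equations give $h,\eta=\eta_0+O(\beta)$ and $y+1-\kappa=\mu b+O(\beta)$. Solving recursively up to order six shows that $\mu=O(\beta)$. In $Q$ we may therefore replace $\hat g$ by $wu$ and $1/(4(1-\eta))$ by $1+y$. This gives, up to $O(\beta)$,
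\[
Q=u^2\big[\tfrac14w^2+2w(1-w)(1+y)+(1-2w+2(1-w)y)^2\big].
\]
With this value of $Q$, equations \eqref{eq:hint} and \eqref{eq:eta} yield $\eta=\eta_0+\varepsilon(\cN-\cN(0))/w+O(\beta^2)$, where
\begin{align*}
\cN&=(1-w)\big(\tfrac12\eta_0+2D\eta_0+\tfrac12Q\big)\\
&=u^2\big[1+6y+2y^2-w(\tfrac92+15y+6y^2)+w^2(\cdots)\big].
\end{align*}
Dividing \eqref{eq:u} by $u$, we obtain
\begin{gather}
D\psi+1-\kappa+\varepsilon\,\cE(\psi)=\mu b+O(\beta^2),\label{eq:jet}\\
\cE=y+\frac12+\frac\kappa4-\frac{1-w}w\Big(\frac y2+y^2+Dy\Big)-4\kappa^2\,\frac{\cN-\cN(0)}w .\notag
\end{gather}

\emph{Step 2: the unperturbed equation.} Let $\psi^0=\sum\psi_jw^j$ be the formal solution of $D\psi^0+1-\kappa=\mu^0b$ with the same sixth coefficient as $\psi$. Then $\rho^6\psi_6\to-\frac{27}{512}$. Write $Y=\kappa-1$ and $\gamma=\mu^0\rho^{-6}$. Differentiating the definition of $\kappa$ gives
\[
DY=\Pi\cdot(Z+2\gamma w^6)\pmod{w^7},\quad\text{where}\quad\Pi=3+7Y+4Y^2,\quad Z=2Y-\frac w{1-w}.
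\]
We have $Y(0)=0$, and the next coefficients are:
\[
\begin{array}{c|ccccc}
j&1&2&3&4&5\\\hline
Y_j&0.6&0.54&0.54&0.486&0.75816\\
Z_j&0.2&0.08&0.08&-0.028&0.51632\\
\Pi_j&4.2&5.22&6.372&7.1604&9.97272
\end{array}
\]
At order six the coefficient $Y_6$ cancels. What remains is
\[
0=6\gamma-3+\sum_{j=1}^5\Pi_jZ_{6-j}=6\gamma+2.09952,
\]
so $\gamma=-0.34992$.

\emph{Step 3: the first correction.} The linearization of $D\psi+1-\kappa$ at $\psi^0$ is $D-\nu$, where $\nu=2\Pi=6+8.4w+\cdots$. Its image is annihilated by taking the coefficient of $w^6$ after multiplication by
\[
e=\exp\Big(-\int_0^w(\nu-6)\frac{dw}w\Big).
\]
By recursion, $\psi-\psi^0=O(\beta)$. Hence \eqref{eq:jet} gives
\[
\rho^{-6}(\mu-\mu^0)=\varepsilon\sum_{j=0}^6e_j\,\cE_{6-j}+O(\beta^2\rho^{-6}),
\]
where $e_j$ and $\cE_j$ are the coefficients of $w^j$ in $e$ and $\cE(\psi^0)$. The error is $O(\rho^4)$.

The sum is an affine function of $\psi_6$ with fixed coefficients, and we need its slope. We have $e_1=-8.4$ and $e_6=-14\psi_6+O(1)$. Moreover,
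\[
y=0.6w+\cdots,\qquad u^2=0.75(1+1.2w+\cdots),\qquad\cN=0.75+0.225w+\cdots,
\]
so that $\cE_0=-1.05$. Denote the derivative with respect to $\psi_6$ by $\delta$. Modulo $w^8$,
\begin{gather*}
\delta\psi^0=w^6+8.4w^7,\qquad\delta y=\delta\kappa=6w^6+58.8w^7,\\
\delta(y/2+y^2+Dy)=39w^6+448.2w^7,\qquad\delta\cN=28.5w^6+253.35w^7 .
\end{gather*}
Therefore
\[
\delta\cE_5=-39-114=-153,\qquad\delta\cE_6=7.5-409.2-1150.2-10.8=-1562.7 .
\]
The slope is $-1562.7+8.4\cdot153+14\cdot1.05=-262.8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cone}]
By Proposition~\ref{prop:res}, $\mu$ has opposite signs at the two ends of the range \eqref{eq:range}. So it vanishes for some $\rho$. Since $\eta\leq\frac34+o(1)$, we obtain (1) and (2).

Multiply \eqref{eq:scal} by $q$ and integrate. Comparing with the flat case $\Psi=1-x^2$, $a=1$, we see that $a-1$ is a positive multiple of $\int qRS\,dx$. The right side of \eqref{eq:scal} is non-negative and not identically zero, so $a>1$.

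We have $u>0$ on any fixed bounded $z$-interval. Beyond such an interval $\eta<\frac12$, and the maximum principle for \eqref{eq:u} gives $u\geq0$. Thus $g$ is monotone on $[0,1]$. It is therefore the first non-constant even eigenfunction of $q^{-1}\partial_xq\Psi\partial_x$. This proves (3) for functions invariant under $U(m)\times U(m)$.

Now consider a harmonic function of degree $e\in[0,\frac12]$ in $R$ whose type under $U(m)\times U(m)$ is non-trivial. Its eigenvalue on the link is $e(e+n-1)\leq m-\frac14$. A spherical harmonic of bidegree $(i,j)$ in one factor contributes at least
\[
\Big(ij+\frac{(m-1)(i+j)}2\Big)\frac{2a}{1\pm x}
\]
to the Dirichlet form, pointwise. If both factors carry a non-trivial type, the eigenvalue is at least $2a(m-1)$. If only one does and $i=j$, it is at least $am$. Both bounds exceed $m-\frac14$. If only one does and $i\neq j$, the function has non-zero charge for the Reeb field, and positivity of the Kohn Laplacian gives $e\geq a|i-j|/2>\frac12$. So no such function exists.
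\end{proof}

\section{Twisted solutions on $\PP^m\times\PP^m$}\label{sec:twisted}

In this section we place the cone in a solution of the auxiliary equations
\begin{equation}\label{eq:tw}
\Lambda B=0,\qquad S-\alpha_0|B|^2-\Lambda\chi=c
\end{equation}
on $X$, with $\chi$ a pull-back of a Fubini--Study form. All functions and forms are $\iota$-invariant.

We will repeatedly use the following form of the implicit function theorem.

\begin{enumerate}
\item[(P)] Let $\cG$ be a $C^1$ map of Banach spaces with a zero $x_0$ at which $d\cG$ has a bounded right inverse. Let $\cG_i\to\cG$ in $C^1$ near $x_0$. Then, for large $i$, the maps $\cG_i$ have zeros $x_i\to x_0$ with the same property. Near $x_i$ the zero set is a $C^1$ submanifold, and each vector of $\ker d\cG(x_0)$ is a limit of tangent vectors at the $x_i$.
\end{enumerate}

\subsection{Weighted spaces}

Choose a fixed point $o\in\PP^m\times\{[1:0:\dots:0]\}$ of $\iota$, and coordinates centred at $o$ in which $\iota$ exchanges the factors of $\CC^m\times\CC^m$. Since $a>1$, we can take the regularized maximum of a small multiple of $R$ and a Fubini--Study potential of size $O(|z|^2)$. After rescaling the coordinates, we obtain a K\"ahler current $\omega_0\in2\pi c_1(\cO(1))$ that is smooth on $X\setminus o$ and equals $dd^cR$ near $o$.

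Extend $r$ to a positive function on $X\setminus o$. Cut off $v_c$, and the scalar curvature $S_c$ of the cone, outside a neighbourhood of $o$. Define $W^{j,q}_\gamma$ by the norm
\[
\Big(\sum_{i\leq j}\int|r^{i-\gamma}\nabla^if|^q\,r^{-2n}\vol_{\omega_0}\Big)^{1/q}.
\]
Let $\delta\in(0,\frac12)$ be such that $1+\delta<a$ and no harmonic function on the cone has degree in $(1,1+\delta]$. One more condition, that $\delta$ avoid a discrete set, is imposed in Lemma~\ref{lem:fred}. Put $p=n/(1-\delta)$ and
\begin{gather*}
\cX=W^{4,p}_{2+\delta},\qquad\cY=\RR S_c\oplus L^p_{\delta-2},\qquad\cZ=L^p_{\delta-1}\cap L^{2p}_{\delta-1},\\
\cW=\RR\oplus\RR v_c\oplus\big(W^{2,p}_{1+\delta}\cap W^{2,2p}_{1+\delta}\big).
\end{gather*}
By Sobolev embedding, $|\nabla^2\varphi|=O(r^\delta)$ for $\varphi\in\cX$, and the elements of $\cW$ are Lipschitz for $\omega_0$. Smooth functions on $X$ belong to $\cW$, and smooth forms are bounded for $\omega_0$. By H\"older's inequality, $v\mapsto|dd^cv|^2$ is a bounded quadratic map $\cW\to\cY$.

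We use the theory of Lockhart and McOwen \cite{LM}. An elliptic system that is asymptotically dilation invariant at $o$ is Fredholm on these spaces for all weights outside a discrete set. Crossing an exceptional weight adds the corresponding homogeneous solutions.

By Theorem~\ref{th:cone}(3), the Laplacian is then an isomorphism from $\cW/\RR$ onto the functions of mean zero in $\cZ$. The same holds for $\omega_\varphi=\omega_0+dd^c\varphi$ when $\varphi\in\cX$ is small. Similarly, $\Delta$ maps $W^{2,p}_\delta$ onto the functions of mean zero in $L^p_{\delta-2}$.

Fix a smooth form $B_0\in2\pi c_1(L)$. We obtain a unique $B_\varphi=B_0+dd^cv$ with $v\in\cW$ and $\Lambda_{\omega_\varphi}B_\varphi=0$. Let $\mathfrak c(\varphi)$ be the coefficient of $v_c$ in $v$.

\begin{lemma}\label{lem:amp}
After modifying $\omega_0$ away from $o$, we may assume that $\mathfrak c(0)$ is a non-zero rational number and that $d\mathfrak c(0)\neq0$.
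\end{lemma}

\begin{proof}
Consider all metrics $\omega_0+dd^c\varphi$ with $\varphi\in C_c^\infty(X\setminus o)$. It suffices to show that $d\mathfrak c\neq0$ at one of them. Suppose not.

For each such metric there is a harmonic function $v^*$ on $X\setminus o$ which equals $r^{-2n}v_c$ modulo $\cW$. By Green's formula, the coefficient of $v_c$ in any $v\in\cW$ is a fixed non-zero multiple of $\int v^*\Delta v$. The variation of $v$ satisfies $\Delta\dot v=\langle B,dd^c\dot\varphi\rangle$. As $B$ is closed and primitive, integration by parts shows that $d\mathfrak c(\dot\varphi)$ is proportional to $\int\dot\varphi\langle B,B^*\rangle$, where $B^*=dd^cv^*$. Thus $\langle B,B^*\rangle\equiv0$ for all these metrics.

Differentiate this identity in a direction $\dot\varphi$ supported in a small ball and its disjoint mirror image. We use $\Delta\dot v=\langle B,dd^c\dot\varphi\rangle$ and $\Delta\dot v^*=\langle B^*,dd^c\dot\varphi\rangle$. The result is a pseudodifferential operator of order two on the ball, which must vanish. Its principal symbol at a unit vector $\xi$ is a non-zero multiple of
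\[
\operatorname{Re}\langle B\xi,B^*\xi\rangle-\langle B\xi,\xi\rangle\langle B^*\xi,\xi\rangle .
\]
Let $e_1,e_2$ be unit eigenvectors of $B$ with different eigenvalues. Taking $\xi$ in their span, we find $B^*_{11}=B^*_{22}$ and $B^*_{12}=0$. Both forms are trace-free, so $B^*=0$ wherever $B\neq0$.

The harmonic form $B$ represents a non-zero class, so it is non-zero on a dense set by unique continuation. Hence $v^*$ is pluriharmonic on $X\setminus o$. This contradicts Hartogs' theorem, since $v^*$ has a pole.
\end{proof}

Set $\alpha_0=\mathfrak c(0)^{-2}\in\QQ$. For a closed form $\chi$ of class $L^p_{\delta-2}$, define
\[
\cF(\varphi,c,\chi)=S_{\omega_\varphi}-\alpha_0|B_\varphi|^2-\Lambda_{\omega_\varphi}\chi-c\ \in\cY .
\]
This is a smooth map, and its $S_c$-component is $1-\alpha_0\mathfrak c(\varphi)^2$.

\begin{lemma}\label{lem:fred}
For $\varphi$ small and any $\chi$, the derivative of $\cF$ in $(\varphi,c)$ has a bounded right inverse on a closed subspace of finite codimension. Its range, together with $\Delta\psi$ for finitely many $\psi\in C_c^\infty(X\setminus o)$, spans $\cY$.
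\end{lemma}

\begin{proof}
First let $\varphi=0$ and $\chi=0$. Linearize the two equations \eqref{eq:tw} as a system
\[
W^{4,p}_{2+\delta}\times W^{2,p}_{1+\delta}\longrightarrow L^p_{\delta-2}\times L^p_{\delta-1}
\]
in $(\dot\varphi,\dot v)$. Its Douglis--Nirenberg symbol is triangular, with the symbols of $-\Delta^2$ and $\Delta$ on the diagonal, and it is asymptotically dilation invariant. So it is Fredholm, for $\delta$ outside a discrete set. If $(f,0)$ is the image of $(\dot\varphi,\dot v)$, then $f=d\cF(\dot\varphi)$. This proves the first claim in this case.

The existence of a right inverse modulo compact operators is stable under small perturbations and under compact ones. The term involving $\chi$ is compact. So the first claim holds in general.

Since $d\mathfrak c\neq0$, the range contains an element with non-zero $S_c$-component. The functions $\Delta\psi+\mathrm{const}$ with $\psi\in C^\infty_c(X\setminus o)$ are dense in $L^p_{\delta-2}$. The second claim follows.
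\end{proof}

We will also need to smooth a metric $\omega=\omega_\varphi$ that is smooth on $X\setminus o$. Let $\widetilde R$ be a smooth strictly plurisubharmonic function on $\CC^n$ with $\widetilde R=R$ for $r\geq\frac12$. Let $\vartheta$ be a cut-off function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Near $o$ put
\begin{equation}\label{eq:smooth}
\omega_\epsilon=dd^c\big(\epsilon^2\widetilde R(\epsilon^{-a}z)+\vartheta(r/\epsilon)\varphi\big).
\end{equation}
For small $\epsilon$ this defines a smooth K\"ahler form on $X$. It equals $\omega$ for $r\geq2\epsilon$ and satisfies $C^{-1}\omega_{FS}\leq\omega_\epsilon\leq C\omega$. Its potentials converge uniformly as $\epsilon\to0$. After radial reparametrization, the $\omega_\epsilon$ are uniformly bi-Lipschitz to a fixed smooth metric. So they satisfy uniform Sobolev and Poincar\'e inequalities.

\subsection{Algebraic twisting forms}

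A hermitian form $P$ on $H^0(X,\cO(k))^*$ can be viewed as a polynomial in the homogeneous coordinates and their conjugates; we call $k$ its level. If $P=\sum|e_a|^2$ for a base point free system $(e_a)$, we write $\theta(P)=dd^c\log P\in2\pi c_1(\cO(k))$.

From now on we treat two cases in parallel. The \emph{conical case} is the one above. In the \emph{smooth case} we take $\omega_0=\omega_{FS}$ and $r=1$, omit $v_c$ and $S_c$, and keep the same $\alpha_0$. Lemma~\ref{lem:fred} holds there too.

\begin{proposition}\label{prop:tw}
There are positive integers $A$ and $\ell$, with $\ell$ even, such that in each of the two cases the map
\[
(\varphi,c,P)\longmapsto\cF\big(\varphi,c,\tfrac A\ell\theta(P)\big)
\]
has a zero at which its derivative has a bounded right inverse. Here $P$ ranges over the sums $\sum|e_a|^2$, with $(e_a)$ a basis of the space $V$ of Section~\ref{sub:family}.
\end{proposition}

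\begin{proof}
\emph{Step 1: a positive twisting current.} In the conical case, $\cF(0,0,0)\in L^p_{\delta-2}$. So $\cF(0,c_0,dd^c\psi_0)=0$ for some $c_0$ and some $\psi_0\in W^{2,p}_\delta$. Add the finitely many directions $dd^c\psi$ of Lemma~\ref{lem:fred} as parameters, approximate $\psi_0$ by compactly supported smooth functions, and apply (P). We obtain
\[
\cF(\varphi_1,c_1,dd^c\psi_1)=0,\qquad\psi_1\in C_c^\infty(X\setminus o),
\]
with $\varphi_1$ small. By elliptic regularity, $\omega_1=\omega_{\varphi_1}$ is smooth on $X\setminus o$. In the smooth case $S$ and $|B|^2$ are constant at $\omega_{FS}$, and we take $\varphi_1=\psi_1=0$.

Choose an integer $A$ such that $\chi_0=A\omega_1+dd^c\psi_1\geq\omega_1$ in both cases. Then $\cF(\varphi_1,c_1-nA,\chi_0)=0$.

\emph{Step 2: algebraic parameters.} Let $\varrho_0$ be the $k_0$-th power of the standard form of level one. The quotients $\varrho/\varrho_0$, with $\varrho$ an invariant hermitian form of level $k_0$, become dense in the invariant $C^2$ functions as $k_0\to\infty$. By Lemma~\ref{lem:fred} we can therefore choose $k_0$ and a finite-dimensional affine family $\varrho_t$ through $\varrho_0$ such that, for
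\[
\chi_t=\chi_0+\tau\big(\theta(\varrho_t)-\theta(\varrho_0)\big),
\]
the map $\cF(\varphi,c,\chi_t)$ has right invertible derivative in $(\varphi,c,t)$ at the zero found in Step~1. Here $\tau>0$ is a small rational number.

Replace $\omega_1$ by its smoothing \eqref{eq:smooth} in $\chi_0-\tau\theta(\varrho_0)$. The result is a smooth K\"ahler form, and the change is bounded and supported in $\{r\leq2\epsilon\}$. So the change is small in $L^p_{\delta-2}$. By Tian's theorem \cite{Tian}, this K\"ahler form is a uniform limit of forms $\theta(\varrho')/e$, with $e$ large and divisible and $\varrho'$ an invariant positive definite form.

The product $\widehat\varrho_t=\varrho_t^{\,e\tau}\varrho'$ is then an invariant positive definite form of level $eA$, for small $t$. The family $\theta(\widehat\varrho_t)/e$ is as close as we wish to $\chi_t$ in $L^p_{\delta-2}$, and has the same $t$-derivatives.

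\emph{Step 3: invariant sections.} Write $\widehat\varrho_t=\varrho_++\varrho_-$, where $\varrho_\pm$ are sums of squares of even and odd sections. For $l$ even, put
\[
q_t=\frac{\varrho_+-\varrho_-}{\varrho_++\varrho_-},\qquad P_t=\tfrac12\,\widehat\varrho_t^{\,l}\,(1+q_t^l).
\]
This is the part of $(\varrho_++\varrho_-)^l$ with an even number of factors $\varrho_-$. It is therefore a sum of squares of a basis of $V$, for $\ell=eAl$. We have
\[
\frac A\ell\theta(P_t)=\frac1e\theta(\widehat\varrho_t)+\frac1{el}dd^c\log(1+q_t^l).
\]
The function $1-q_t^2$ is comparable to the squared distance to the fixed locus of $\iota$. Hence $|\nabla q_t|^2$, $|\partial_tq_t|$ and $|\nabla\partial_tq_t|^2$ are $O(1-q_t^2)$. Also $(l(1-q^2))^jq^{l-3}$ is bounded uniformly in $l$, for $j\leq2$.

It follows that the last term above and its $t$-derivatives are bounded uniformly in $l$. They tend to zero locally uniformly off the fixed locus, and hence in $L^p_{\delta-2}$.

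Now apply (P). The numbers $k_0,\tau,e,l$ can be taken the same in both cases.
\end{proof}

\section{From twisted solutions to gravitating vortices}\label{sec:vortices}

We now realize the twisting form by the Higgs fields $s_j$. The difficulty is to keep the polarization fixed while leaving the fields enough freedom.

\subsection{Balanced frames}

For $s\in T$, put $P(s)=\sum_j|s_j|^2$ and $f_j=|s_j|^2/P(s)$. Consider the map
\[
\cG(\varphi,c,s)=\Big(\cF\big(\varphi,c,\tfrac A\ell\theta(P(s))\big),\ \big(\av f_j-\tfrac1N\big)_j\Big).
\]
It takes values in $\cY\times\RR^N_0$, where $\RR^N_0$ is the space of vectors with sum zero. Call a real subspace $U\subset V^N$ \emph{generic} if $U+iU=V^N$.

\begin{lemma}\label{lem:frame}
In each of the two cases, $\cG$ has a zero at which $d\cG$ has a bounded right inverse and $\ker d\cG$ contains $0\times0\times U$ for a generic subspace $U$.
\end{lemma}

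\begin{proof}
Take the zero $(\varphi,c,P)$ of Proposition~\ref{prop:tw}. Define a positive hermitian form on $V$ by $\mathsf Q(e)=\av(|e|^2/P)$. Choose a $\mathsf Q$-orthogonal basis $e_1,\dots,e_{N-1}$ with $P=\sum|e_a|^2$, and put
\[
s_j=N^{-1/2}\sum_ae^{2\pi iaj/N}e_a .
\]
Then $P(s)=P$ and $\mathsf Q(s_j)=1/N$. Also $s\in T$, by Vandermonde's determinant. So $\cG(\varphi,c,s)=0$.

With $\mathsf Q$ held fixed, consider the derivative at $s$ of the map
\[
s\longmapsto\big(P(s),\mathsf Q(s_1),\dots,\mathsf Q(s_N)\big).
\]
Its components are the real parts of complex linear functionals of $\dot s$. A complex linear relation among these functionals has the form
\[
\sum_j\mathsf Q(\dot s_j,\mathsf As_j)=\sum_jb_j\,\mathsf Q(\dot s_j,s_j)\qquad\text{for all }\dot s,
\]
with $\mathsf A\in\operatorname{End}V$ and $b_j\in\CC$. It forces every $s_j$ to be an eigenvector of $\mathsf A$. Since $s\in T$, the endomorphism $\mathsf A$ is a scalar. So the only relation is the trace identity $\tr(\mathsf QP(s))=\sum_j\mathsf Q(s_j)$.

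There are two consequences. First, the derivative is onto the hyperplane defined by this identity. Second, its kernel $U$ is generic: it is the preimage of the purely imaginary vectors under a surjective complex linear map.

The first consequence lets us realize any $\dot P$. It also lets us prescribe any variation of $(\av f_j)$ in $\RR^N_0$ while keeping $P$ fixed. With Proposition~\ref{prop:tw}, this gives the right inverse. Clearly $0\times0\times U\subset\ker d\cG$.
\end{proof}

\subsection{The adiabatic limit}

Let $d\to\infty$, and fix the remaining constants of Section~\ref{sub:family} by
\begin{equation}\label{eq:const}
\alpha=\frac{\alpha_0}{d^2},\qquad\lambda=\frac{A}{2\ell\alpha},\qquad K=d^6 .
\end{equation}
They are rational, and are the same in the conical and the smooth case.

Give $\cO(\ell)$ the metric $e^{-\xi_0}/P(s)$. Give the $K$ trivial bundles attached to $s_j$ the metric $(K/\lambda)e^{-\xi_j}$, with $\av\xi_j=0$. Then
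\[
\Theta_0=\theta(P(s))+dd^c\xi_0,\qquad\Theta_j=dd^c\xi_j,\qquad\Phi_j=\frac\lambda Kf_je^{\xi_j-\xi_0}.
\]
With $F=\sum_jf_je^{\xi_j}$, we have $\Phi=\lambda Fe^{-\xi_0}$. We first solve
\begin{equation}\label{eq:xi}
\Delta\xi_0+\lambda(Fe^{-\xi_0}-1)=-\Lambda\theta(P(s)),\qquad\Delta\xi_j=\Phi_j-\av\Phi_j .
\end{equation}
These equations give \eqref{eq:vortex} provided that $\av\Phi_j=\bar\Phi$ for all $j$.

Put $\|\xi\|_\lambda=\|\xi\|_{\cW}+\lambda\|\xi\|_{\cZ}$. In this subsection $o(1)$ refers to $d\to\infty$.

\begin{lemma}\label{lem:res}
Uniformly for $\varphi$ small and $\lambda$ large, $\Delta-\lambda\colon\cW\to\cZ$ is invertible, and
\[
\|\xi\|_\lambda\leq C\|(\Delta-\lambda)\xi\|_{\cZ},\qquad\sup|\xi|+\|d\xi\|_{L^{2p}}\leq o(1)\|\xi\|_\lambda .
\]
\end{lemma}

\begin{proof}
By the choice of $p$, the space $L^{2p}_{\delta-1}$ is the unweighted $L^{2p}$, and $L^p_{\delta-1}=L^p(r^{-n}\vol)$. Since $n<2n-2$, the function $r^{-n}$ is superharmonic near $o$. So $\Delta r^{-n}\leq Cr^{-n}$ everywhere.

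Multiply $(\Delta-\lambda)\xi$ by $|\xi|^{2p-2}\xi$, and then by $|\xi|^{p-2}\xi\,r^{-n}$, and integrate by parts. There are no boundary terms at $o$, as $\xi$ is Lipschitz. We find $\lambda\|\xi\|_\cZ\leq C\|(\Delta-\lambda)\xi\|_\cZ$. This bounds $\|\Delta\xi\|_\cZ$, and hence $\|\xi\|_\cW$. The operator has index zero, so it is invertible.

If $\|\xi\|_\lambda=1$, then $\xi$ is uniformly Lipschitz and $\|\xi\|_{L^{2p}}\leq C/\lambda$. Hence $\sup|\xi|=o(1)$. Also $\int|d\xi|^2\leq C\int|\xi\Delta\xi|=o(1)$, and $d\xi$ is bounded. So $\|d\xi\|_{L^{2p}}=o(1)$.
\end{proof}

\begin{proposition}\label{prop:sol}
For $d$ large, there is $s\in T$ for which \eqref{eq:vortex}--\eqref{eq:scalar} has a smooth solution. There is also a $C^1$ submanifold $\Gamma\subset T$, with generic tangent spaces, such that for each $s\in\Gamma$ these equations have a solution on $X\setminus o$ with the following form. It is smooth on $X\setminus o$, its K\"ahler form is $\omega_0+dd^c\varphi$ with $\varphi\in\cX$, and the potentials of its hermitian metrics lie in $\cW$.
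\end{proposition}

\begin{proof}
Let $(\varphi,c,s)$ range over a small neighbourhood of the zero in Lemma~\ref{lem:frame}. Write \eqref{eq:xi} as
\begin{gather*}
\xi_0=(\Delta-\lambda)^{-1}\big[-\Lambda\theta-\lambda(e^{-\xi_0}-1+\xi_0)-\lambda(F-1)e^{-\xi_0}\big],\\
\xi_j=\Delta^{-1}(\Phi_j-\av\Phi_j).
\end{gather*}
Use the norm $\|\xi_0\|_\lambda+\lambda^2\sum_j\|\xi_j\|_\cW$. Note that $\lambda/K=O(\lambda^{-2})$ and $F-1=\sum_jf_j(e^{\xi_j}-1)$.

By Lemma~\ref{lem:res}, the right side maps a ball of fixed radius into itself, and its derivative in $\xi$ is $o(1)$. Its derivatives in $(\varphi,s)$ are uniformly bounded. So there is a solution, which is a $C^1$ function of $(\varphi,s)$ and is uniformly bounded in this norm together with its first derivatives.

Since $\alpha d^2=\alpha_0$ and $2\alpha\lambda=A/\ell$, equation \eqref{eq:scalar} says that $\cF(\varphi,c,\frac A\ell\theta(P(s)))$ equals
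\begin{equation}\label{eq:err}
\frac A\ell\Delta(\xi_0+Fe^{-\xi_0})+\alpha\Big[|\Theta_0|^2-(\Lambda\Theta_0)^2+K\sum_{j=1}^N\big(|\Theta_j|^2-\Phi_j^2\big)\Big].
\end{equation}
As a map into $\cY$, the bracket is bounded in $C^1$, and $\alpha\to0$. Next,
\[
\Delta(\xi_0+Fe^{-\xi_0})=(1-e^{-\xi_0})\Delta\xi_0+e^{-\xi_0}|\partial\xi_0|^2+\Delta\big((F-1)e^{-\xi_0}\big).
\]
The last term is $O(\lambda^{-2})$ in $C^1$. The first two are $o(1)$ in $C^1$, by the second estimate of Lemma~\ref{lem:res} applied to $\xi_0$ and to its derivatives in $(\varphi,s)$. So \eqref{eq:err} tends to zero in $C^1$.

Integrating the first equation in \eqref{eq:xi} gives $\sum_j\av\Phi_j=N\bar\Phi$. Thus the vector with entries
\[
\frac{\av\Phi_j}{N\bar\Phi}-\frac1N
\]
lies in $\RR^N_0$. It converges to $(\av f_j-1/N)_j$ in $C^1$.

The full system \eqref{eq:vortex}--\eqref{eq:scalar} is therefore the zero set of a map $\cG_d$, and $\cG_d\to\cG$ in $C^1$. By (P) it has solutions in both cases. Since $\varphi$ is locally $C^{2,\gamma}$, elliptic bootstrapping shows that they are smooth on $X$, respectively on $X\setminus o$.

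In the conical case, (P) also shows that the manifold of solutions has a tangent subspace close to $0\times0\times U$. Take a small submanifold with this tangent space. It projects diffeomorphically onto a submanifold $\Gamma\subset T$, whose tangent spaces are close to $U$ and hence generic.
\end{proof}

\section{Non-existence and Galois conjugation}\label{sec:non}

In this section we show that $\Gamma\cap T_{\rm sol}=\emptyset$, and deduce the main results. Fix $d$ as in Proposition~\ref{prop:sol}.

\subsection{A singular solution excludes smooth ones}

Let $s\in\Gamma$, and let $\omega$ be the K\"ahler form of the singular solution. Let $\varphi_\epsilon$ and $\varphi_\infty$ be potentials, relative to $\omega_{FS}$, of the smoothings \eqref{eq:smooth} and of $\omega$. We normalize them so that $\varphi_\epsilon\to\varphi_\infty$ uniformly. Since $a>1$, the function $\varphi_\infty$ is not smooth.

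\begin{lemma}\label{lem:approx}
There are smooth invariant metrics $H_\epsilon$ on $E_s$ such that, for the K\"ahler form on $M$ defined by $\omega_\epsilon$,
\[
\Lambda\Theta_{H_\epsilon}=0,\qquad\big\|S-\alpha|\Theta_{H_\epsilon}|^2-c\big\|_{L^1}\to0 .
\]
In particular, $E_s$ is polystable.
\end{lemma}

\begin{proof}
Replace each potential $\xi\in\cW$ of the singular hermitian metrics by
\[
\xi(o)+\vartheta(r/\epsilon)(\xi-\xi(o)).
\]
For these smooth metrics and $\omega_\epsilon$, the errors in \eqref{eq:vortex} are supported in $\{r\leq2\epsilon\}$. They are bounded by $C(\epsilon^{-1}+|\nabla^2\xi|)$ on the support of $\vartheta(r/\epsilon)$, and by $C$ elsewhere. So they tend to zero in $L^q$ for $q=3n/2$.

We correct the potentials by functions $\upsilon_L$, $\upsilon_0$ and $\upsilon_i$. The equation for $\upsilon_L$ is a Poisson equation. The others have the form
\[
\Delta\upsilon_0+\sum_i\Phi_i(e^{\upsilon_i-\upsilon_0}-1)=e_0,\qquad\Delta\upsilon_i-\Phi_i(e^{\upsilon_i-\upsilon_0}-1)=e_i,
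\]
where $e_0+\sum e_i$ has integral zero because the degree is zero. Their linear part has the quadratic form
\[
\int|\partial\upsilon_0|^2+\sum_i\int\big(|\partial\upsilon_i|^2+\Phi_i(\upsilon_i-\upsilon_0)^2\big).
\]
By the uniform Poincar\'e inequality, this form is uniformly coercive modulo a common additive constant. As $q>n$, the uniform Sobolev inequality and Moser iteration bound the inverse from $L^q$ to $L^\infty$, uniformly in $\epsilon$.

The contraction principle gives smooth solutions with $\sup|\upsilon|\to0$. Then $\|dd^c\upsilon\|_{L^2}=\|\Delta\upsilon\|_{L^2}\to0$, and $\|d\upsilon\|_{L^2}\to0$.

The function $|\Theta_H|^2$ is quadratic in the curvatures on $X$, the $\nabla s_i$ and the $\Phi_i$. So the correction changes it by $o(1)$ in $L^1$. Before the correction, \eqref{eq:scalar} holds outside $\{r\leq2\epsilon\}$. On that set the $L^1$ norms of all its terms tend to zero, since the curvatures have size $r^{-2}$ or less in the weighted $L^p$ sense and $2n>2$. This proves the estimate. Polystability follows from the existence of a Hermitian--Yang--Mills metric.
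\end{proof}

\begin{proposition}\label{prop:non}
If $s\in\Gamma$, then \eqref{eq:KYM} has no solution on $(M,\mathcal L,E_s)$.
\end{proposition}

\begin{proof}
Suppose it has one. By Lemma~\ref{lem:open}, there is an invariant solution $(\phi_0,H_0)$. By Proposition~\ref{prop:slope} it minimizes $\cM$. Apply the same proposition starting from $(\varphi_\epsilon,H_\epsilon)$. With Lemma~\ref{lem:approx}, this gives
\[
\cM(\varphi_\epsilon,H_\epsilon)\to\cM(\phi_0,H_0)=\min\cM .
\]

Fix $\epsilon'>0$ and let $\chi=\omega_{\epsilon'}$. For small $t>0$, Lemma~\ref{lem:open} provides solutions $(\phi_t,H_t)$ of the equations twisted by $t\chi$, with $\phi_t\to\phi_0$. They minimize $\cM+t\cJ_\chi$, again by Proposition~\ref{prop:slope}. Hence
\[
\cM(\varphi_\epsilon,H_\epsilon)+t\cJ_\chi(\varphi_\epsilon)\geq\min\cM+t\cJ_\chi(\phi_t).
\]
Letting $\epsilon\to0$ and then $t\to0$, we obtain
\[
\liminf_{\epsilon\to0}\cJ_\chi(\varphi_\epsilon)\geq\cJ_\chi(\phi_0).
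\]

On potentials pulled back from $X$, the difference $\cJ_\chi(\phi)-\cJ_\chi(\varphi_{\epsilon'})$ is a fixed multiple of Aubin's functional $I-J$, based at $\varphi_{\epsilon'}$. So it is comparable to
\[
I(\varphi_{\epsilon'},\phi)=\int_X(\phi-\varphi_{\epsilon'})\big(\omega_{\epsilon'}^n-(\omega_{FS}+dd^c\phi)^n\big),
\]
with constants independent of $\epsilon'$. For $\phi=\varphi_\epsilon$ this is at most $C\sup|\varphi_\epsilon-\varphi_{\epsilon'}|$. For $\phi=\phi_0$ it bounds the Dirichlet energy of $\phi_0-\varphi_{\epsilon'}$, computed with the fixed smooth metric $\omega_{FS}+dd^c\phi_0$.

Let $\epsilon'\to0$. By the Poincar\'e inequality, $\phi_0-\varphi_\infty$ is constant. This is impossible, because $\phi_0$ is smooth and $\varphi_\infty$ is not.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take the data of Section~\ref{sub:family}, with the constants \eqref{eq:const}. The set $T_{\rm sol}$ is non-empty by Proposition~\ref{prop:sol} and open by Lemma~\ref{lem:open}. It is disjoint from $\Gamma$ by Proposition~\ref{prop:non}, and the bundles parametrized by $\Gamma$ are polystable by Lemma~\ref{lem:approx}.

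Suppose a polynomial vanishes on an open subset of $\Gamma$. Its differential is complex linear and vanishes on the tangent spaces of $\Gamma$, which are generic. So all its first partial derivatives vanish on that subset. By induction, the polynomial is zero.

A proper algebraic subvariety therefore meets $\Gamma$ in a closed nowhere dense subset. By Baire's theorem, countably many of them cannot cover $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:galois} and Corollary~\ref{cor:none}]
Use the monomial basis of $V$ to define coordinates on $T$. There are countably many hypersurfaces defined over $\QQ$. By Theorem~\ref{th:main}, both $T_{\rm sol}$ and $\Gamma$ contain points outside their union. Choose such points $s\in T_{\rm sol}$ and $s'\in\Gamma$.

The coordinates of each are algebraically independent over $\QQ$. So there is $\varsigma\in\Aut(\CC)$ with $\varsigma(s)=s'$. Since $M$, $\mathcal L$ and the family are defined over $\QQ$, the conjugate of $(M,\mathcal L,E_s)$ is $(M,\mathcal L,E_{s'})$. The first triple admits a solution and the second does not, and both bundles are polystable. A property invariant under $\Aut(\CC)$ holds for both triples or for neither.
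\end{proof}

\end{document}
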